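\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mdeg}{mdeg}
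\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\title[Sharp upper Ricci bound in a Hodge class]
{Foliations, multiplier ideals and the sharp upper bound of Ricci curvature in a Hodge class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $n$-dimensional submanifold of projective space has Ricci curvature at most $n+1$. We show that the same constant works for every ample line bundle $L$: for each $t>n+1$, the class $c_1(L)$ contains a K\"ahler metric with $\Ric\omega<t\omega$. This is optimal, and it turns Mori's nefness of $K_X+(n+1)L$ into a pointwise inequality. If no such metric existed, the multiplier ideals of a destabilizing ray would violate a pseudoeffectivity theorem, which we prove for all polarized families over a curve.
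\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$ and $L$ an ample line bundle. We ask how small the Ricci curvature of a K\"ahler metric in $c_1(L)$ can be made. Normalize $\Ric\omega$ to represent $c_1(X)$ and put
\begin{equation*}
\lambda(X,L):=\inf\big\{t\in\R:\ \Ric\omega\leq t\omega\ \text{ for some K\"ahler metric }\omega\in c_1(L)\big\}.
\end{equation*}
If $L$ is very ample, one restricts the Fubini--Study metric and the Gauss equation gives
\begin{equation}\label{bound}
\lambda(X,L)\leq n+1.
\end{equation}
Passing to cohomology, \eqref{bound} implies that $K_X+(n+1)L$ is nef. By Mori's cone theorem \cite{Mor82}, this consequence holds for every ample $L$. Fujita \cite{Fuj87} conjectured that the adjoint bundle is even globally generated. After a long series of effective bounds, from \cite{AS95} to \cite{Han26}, a proof has recently been announced in \cite{OAI26}.

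These results leave open whether \eqref{bound} itself survives for ample $L$. The difficulty is that one and the same metric has to appear on both sides of $\Ric\omega\leq t\omega$. For a prescribed difference $t\omega-\Ric\omega$ this is a twisted K\"ahler--Einstein equation of Fano type, which is obstructed in general. By \cite{Zha24} it can be solved when $0<t<\delta(L)$. However, the stability threshold satisfies $\delta(L)\leq (n+1)(L^n)^{-1/n}$ \cite{BJ20}, so this range can lie entirely below the values of $t$ for which $K_X+tL$ is ample. Embedding by a very ample multiple $mL$ gives $\lambda\leq m(n+1)$, but $m$ is unbounded in each dimension. The greatest \emph{lower} bound of the Ricci curvature has been studied extensively (see \cite{Sze11}, \cite{BBJ21}). For $\lambda(X,L)$ we know of no published bound depending on $n$ alone, nor of a printed source for the question.

In this paper we prove \eqref{bound} for all polarized manifolds. To state a scale-invariant version, let $\ell(L)$ be the supremum of the numbers $\ell>0$ with the following property: $L^d\cdot Z\geq\ell^d$ for every rationally connected subvariety $Z$ of dimension $d\geq1$ through a very general point of $X$. Degrees are integers, so $\ell(L)\geq1$. If $X$ is not uniruled, then $\ell(L)=\infty$.

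\begin{thmA}
Let $L$ be an ample line bundle on a projective manifold $X$ of dimension $n$. For every $t>n+1$ there is a K\"ahler metric $\omega\in c_1(L)$ such that
\begin{equation*}
\Ric\omega<t\omega .
\end{equation*}
More generally, such a metric exists whenever $K_X+tL$ is ample and $t>(n+1)/\ell(L)$.
\end{thmA}

The first statement follows from the second by Mori's theorem. Since $\lambda(\P^n,\cO(1))=n+1$, the maximum of $\lambda$ in dimension $n$ is exactly $n+1$. Theorem A does not say that the infimum defining $\lambda$ is attained. We do obtain a metric with $\Ric\omega<(n+1)\omega$ unless $\ell(L)=1$ (Corollary \ref{consequences}). In that remaining case we do not decide whether $\Ric\omega\leq(n+1)\omega$ can always be achieved.

The constant $n+1$ comes from an algebraic statement about families. For a fibration $f\colon\cX\to Y$ over a curve, write
\begin{equation*}
K^{\log}_{\cX/Y}:=K_\cX-f^*K_Y-\sum_{y\in Y}\big(f^*y-(f^*y)_{\mathrm{red}}\big).
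\end{equation*}

\begin{thmB}
Let $f\colon\cX\to Y$ be a surjective morphism with connected fibers from a projective manifold of dimension $n+1$ to a smooth curve. Let $\cL$ be an $f$-nef $\Q$-line bundle which is ample on the general fiber and satisfies $\cL^{n+1}\geq0$. Let $\ell>0$ be such that $\cL^d\cdot Z\geq\ell^d$ for every rationally connected subvariety $Z$ of a fiber, of dimension $d\geq1$, through a very general point of $\cX$. Then
\begin{equation*}
K^{\log}_{\cX/Y}+\frac{n+1}{\ell}\,\cL
\end{equation*}
is pseudoeffective. In particular, $K_{\cX/Y}+(n+1)\cL$ is pseudoeffective if $\cL$ restricts to a line bundle on the general fiber.
\end{thmB}

For nef $\cL$, the last assertion follows from Mori's theorem and the positivity of twisted relative canonical bundles \cite{BP08a}. Theorem B replaces nefness by the sign of a single intersection number. It is sharp for projective bundles, where $K_{\cX/Y}+(n+1)\cO(1)$ is numerically $\cO(1)^{n+1}$ times a fiber.

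Let us describe the argument and where its ingredients come from. To prove Theorem B we test against a movable curve class. The positive part of the Harder--Narasimhan filtration of the relative tangent sheaf is a flag of algebraic foliations, by Campana--P\u{a}un \cite{CP19}. We bound $\deg f_*\cL^m$ by expanding sections along many general leaves. Slope estimates for jets go back to Ran--Clemens \cite{RC00}, and Lyu--Zhang \cite{LZ26} recently made them sharp for semistable tangent bundles. Here we assume no semistability, and we never differentiate across the leaves. The leading exponents are then counted with the Brunn--Minkowski inequality, a device familiar from Newton--Okounkov theory \cite{KK12}.

For Theorem A we let the form $t\omega-\Ric\omega$ vary together with $\omega$. This leads to a Ding-type functional built from the pluricanonical Bergman kernels of Berndtsson--P\u{a}un \cite{BP08a}. These are also the building blocks of Tsuji's supercanonical metric \cite{Tsu11}. If the functional is not coercive, geodesic segments converge to a destabilizing ray, as in \cite{DH17}, \cite{BBJ21}, \cite{DZ24}. The multiplier ideals of the ray define test configurations, following Berman--Boucksom--Jonsson \cite{BBJ21}. As there and in Hisamoto \cite{His19}, a one-sided comparison of Monge--Amp\`ere slopes suffices, so the ray need not be maximal. Theorem B then gives a contradiction. Fujita's conjecture is not used.

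\section{Preliminary}

\subsection{Potentials of finite energy}
We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Fix a Hermitian metric on $L$ with positive curvature $\omega_0$, and a smooth volume form $\Omega$ of total mass one. Write $\omega_\phi=\omega_0+dd^c\phi$ and $V=L^n$. The Monge--Amp\`ere energy is
\begin{equation*}
E(\phi)=\frac{1}{(n+1)V}\sum_{i=0}^n\int_X\phi\,\omega_\phi^i\wedge\omega_0^{n-i}.
\end{equation*}
It extends to all $\omega_0$-psh functions. The extension is non-decreasing, continuous along decreasing sequences, and upper semicontinuous in $L^1$. Let $\cE^1=\{E>-\infty\}$. We denote by $\cE^1_0\subset\cE^1$ the subset where $\sup_X\phi=0$, and by $\cH_0\subset\cE_0^1$ the set of smooth $\phi$ with $\omega_\phi>0$. The sets $\{\phi\in\cE_0^1:E(\phi)\geq-T\}$ are compact in $L^1$. We refer to \cite{GZ17} for these facts.

\begin{thm}[\cite{BB11}, Theorem 1.1]\label{MT}
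For each $p>0$ there is $C_p>0$ such that
\begin{equation*}
\log\int_Xe^{-p\phi}\,\Omega\leq C_p\big(1-E(\phi)\big)\qquad(\phi\in\cE_0^1).
\end{equation*}
\end{thm}

The reference treats $\cH_0$, and the general case follows by decreasing approximation.

A path $\phi^r$ of potentials is identified with the $S^1$-invariant function
\begin{equation*}
\Phi(x,\tau)=\phi^r(x),\qquad r=-\log\abs{\tau}^2,
\end{equation*}
where $\tau$ lies in the unit disk $\D$. Given $\phi\in\cH_0$ and $T>0$, the weak geodesic $(\phi^r)_{0\leq r\leq T}$ from $0$ to $\phi$ is the largest $\omega_0$-psh function on the product of $X$ with the annulus whose boundary values are at most $0$ and $\phi$. It is continuous up to the boundary, it takes these boundary values, and $E(\phi^r)$ is affine in $r$ \cite{Che00}. Since $\phi\leq\phi^r\leq0$, we have $\sup_X\phi^r=0$.

\subsection{Bergman energy of the adjoint bundle}\label{Bergman}
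Let $t>0$ be rational with $K_X+tL$ ample. Fix $k_1$ such that $k_1t\in\N$ and $k_1(K_X+tL)$ is very ample, and call the positive multiples of $k_1$ \emph{admissible}. Our reference data define a metric on $K_X+tL$ with curvature
\begin{equation*}
\theta:=t\omega_0-\Ric\Omega .
\end{equation*}
For admissible $k$, $s\in H^0(X,k(K_X+tL))$ and $\phi\in\cE^1$, set
\begin{equation*}
I(s,\phi):=\int_X\abs{s}^{2/k}e^{-t\phi}\,\Omega,\qquad
B_k(\phi):=\sup_{s\neq0}\ \log\frac{\sup_X\abs{s}^{2/k}}{I(s,\phi)} .
\end{equation*}

\begin{lem}\label{Bk}
The functionals $B_k$ have the following properties.
\begin{itemize}
\item[(1)] $-\log\int_Xe^{-t\phi}\Omega\leq B_k(\phi)\leq B_{k'}(\phi)$ if $k$ divides $k'$.
\item[(2)] $B_k(0)\leq C_0$ for a constant $C_0\geq0$ independent of $k$.
\item[(3)] $B_k$ is convex along the weak geodesics above.
\item[(4)] If $\phi_j\in\cE_0^1$ have bounded energy and $\phi_j\to\phi$ in $L^1$, then $e^{-t\phi_j}\to e^{-t\phi}$ in $L^1$, and $B_k(\phi)\leq\liminf_jB_k(\phi_j)$.
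\end{itemize}
\end{lem}

\begin{proof}
The first inequality in (1) is clear, and the second follows by taking powers of sections. The function $u=\frac1k\log\abs{s}^2$ is $\theta$-psh, so $\sup_Xu\leq\int_Xu\,\Omega+C_0$. Jensen's inequality then gives (2).

For (3), consider the continuous function
\begin{equation*}
b(x,\tau)=\sup_{s\neq0}\ \log\frac{\abs{s(x)}^{2/k}}{I(s,\phi^r)} .
\end{equation*}
This is the weight of the fiberwise $k$-Bergman metric of the product family, twisted by $ktL$ with the semipositive metric $e^{-kt\Phi}$. The theorem of Berndtsson--P\u{a}un states that this metric is semipositive (\cite{BP08a}; see also \cite[\S1.2]{BP08b}). Thus $b(x,\cdot)$ is subharmonic, hence convex in $r$, and so is $B_k(\phi^r)=\sup_xb(x,\tau)$.

In (4), the functions $e^{-t\phi_j}$ converge in measure and are bounded in $L^2$ by Theorem \ref{MT}. Hence they converge in $L^1$, and $I(s,\phi_j)\to I(s,\phi)$ for each $s$.
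\end{proof}

\subsection{Slopes along movable curves}
On a projective manifold, a divisor is pseudoeffective if and only if it has non-negative degree on every movable curve class $\gamma$ \cite{BDPP13}. It is enough to test rational classes in the interior of the movable cone.

The slope $c_1(\cF)\cdot\gamma/\operatorname{rank}\cF$ has the usual properties. Torsion-free sheaves have Harder--Narasimhan filtrations, and reflexive tensor products of semistable sheaves are semistable \cite{GKP16}. A semistable bundle on a curve pulls back to a $\gamma$-semistable bundle, because its $\Q$-twist of degree zero is nef. We also need the following result.

\begin{thm}[\cite{CP19}, Theorem 1.1]\label{CP}
Let $\cF$ be a foliation on a projective manifold whose minimal slope is positive for some movable class. Then the leaves of $\cF$ are algebraic, and the closure of a general leaf is rationally connected.
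\end{thm}

\section{Pseudoeffectivity of the relative adjoint class}

Let $f$, $\cL$, $\ell$ be as in Theorem B, except that we make no assumption on the sign of $\cL^{n+1}$. Let $F$ be the class of a fiber. We will prove that every movable class $\gamma$ satisfies
\begin{equation}\label{goal}
(\cL-eF)\cdot\gamma\ \geq\ -\frac{\ell}{n+1}\,K^{\log}_{\cX/Y}\cdot\gamma,
\qquad e:=\frac{\cL^{n+1}}{(n+1)\,\cL^n\cdot F}.
\end{equation}
Since $F\cdot\gamma\geq0$, this implies Theorem B.

Both sides of \eqref{goal} are continuous in $\cL$ and homogeneous in $(\cL,\ell)$. The hypothesis on $\ell$ persists when an ample class is added to $\cL$. We may therefore assume that $\cL$ is an $f$-ample line bundle.

\subsection{A flag of foliations}
The saturated subsheaf $\cT=\ker df\subset T_\cX$ has $c_1(\cT)=-K^{\log}_{\cX/Y}$. Let
\begin{equation*}
0=\cF_0\subset\cF_1\subset\dots\subset\cF_\nu\subset\cT
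\end{equation*}
be the part of its Harder--Narasimhan filtration with positive slopes. We allow $\nu=0$. Thus $Q_j=\cF_j/\cF_{j-1}$ is semistable of slope $\mu_j$, where $\mu_1>\dots>\mu_\nu>0$, and the slopes of $\cT/\cF_\nu$ are non-positive. Put $d_j=\operatorname{rank}\cF_j$ and $\mu_{\nu+1}:=0$. Then
\begin{equation}\label{degF}
\sum_{j=1}^\nu(\mu_j-\mu_{j+1})\,d_j=c_1(\cF_\nu)\cdot\gamma\ \geq\ -K^{\log}_{\cX/Y}\cdot\gamma .
\end{equation}
The Lie bracket $\bigwedge^2\cF_j\to\cT/\cF_j$ vanishes, since the slopes of the source are at least $2\mu_j$ and those of the target are less than $\mu_j$. Hence each $\cF_j$ is a foliation, and Theorem \ref{CP} applies to it.

Let $\cU\subset\cX$ be the open set where all the $\cF_j$ are subbundles of $T_\cX$. Its complement has codimension at least two. Near each point of $\cU$ the Frobenius theorem gives coordinates $(z^{(1)},\dots,z^{(\nu)},w)$, arranged in blocks, such that $\cF_j$ is spanned by the coordinate fields of the first $j$ blocks. Let $Z_j(x)$ be the germ at $x\in\cU$ of the leaf of $\cF_j$. In particular $Z_0(x)=\{x\}$. We use $z=(z^{(1)},\dots,z^{(\nu)})$, centered at $x$, as coordinates on $Z_\nu(x)$.

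A monomial $z^\alpha$ has multidegree
\begin{equation*}
\mdeg\alpha=\big(\abs{\alpha^{(1)}},\dots,\abs{\alpha^{(\nu)}}\big)\in\N^\nu .
\end{equation*}
We order $\N^\nu$ lexicographically, \emph{the last entry being the most significant}. We order exponents $\alpha$ first by multidegree and then lexicographically. Both are well-orders compatible with addition. Under a change of adapted coordinates, the new $j$-th block is a linear function of $z^{(j)}$ plus terms of larger multidegree. The linear parts are the transition matrices of $Q_j^*$.

For the rest of this section, $X$ denotes a very general fiber, $L=\cL|_X$ and $N_m=h^0(X,mL)$. Take a Zariski dense sequence $x_1,x_2,\dots$ in $X\cap\cU$ such that every $(x_1,\dots,x_q)$ is very general in $X^q$. Only countably many conditions will be imposed on these choices. Fix adapted coordinates and a frame of $L$ at each $x_i$.

For $0\neq s\in H^0(X,mL)$, let $i$ be the first index such that $s|_{Z_\nu(x_i)}\not\equiv0$, and let $\alpha$ be the least exponent in the expansion of this germ. Let $\Lambda_m$ be the set of pairs $(i,\alpha)$ obtained in this way. Gaussian elimination shows that $\Lambda_m$ has $N_m$ elements.

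\subsection{Degree of the direct image}

\begin{prop}\label{degree}
The vector bundle $\cV=f_*\cL^m$ satisfies
\begin{equation*}
(F\cdot\gamma)\deg\cV\ \leq\ mN_m\,\cL\cdot\gamma-\sum_{(i,\alpha)\in\Lambda_m}\ \sum_{j=1}^\nu\mu_j\abs{\alpha^{(j)}} .
\end{equation*}
\end{prop}

\begin{proof}
We first filter the tensor powers of $\cV$. A rational section $u$ of $\cV^{\otimes p}$, regular at $f(x)$, defines a germ on $Z_\nu(x)^p$ at $(x,\dots,x)$. Call the least total multidegree occurring in a germ its \emph{order}. Let $\ord u\in\N^\nu\cup\{\infty\}$ be the minimum of this order over $x\in\cU$.

If $\ord u\geq\bk=(k_1,\dots,k_\nu)$, the part of multidegree $\bk$ is independent of the coordinates. It defines a section of
\begin{equation*}
\cG_{p,\bk}:=\Big(\cL^{mp}\otimes\bigotimes_{j=1}^\nu\Sym^{k_j}\big((Q_j^*)^{\oplus p}\big)\Big)^{**},
\end{equation*}
which is regular over the open subset of $Y$ where $u$ is regular. The sheaf $\cG_{p,\bk}$ is $\gamma$-semistable of slope $mp\,\cL\cdot\gamma-\sum_j\mu_jk_j$.

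Functions on $Y$ are constant along the leaves, so this construction is $\cO_Y$-linear. Hence $\ord$ defines a finite filtration of $\cV^{\otimes p}$ by subbundles. Its graded piece $\cW_{p,\bk}$ comes with a morphism $f^*\cW_{p,\bk}\to\cG_{p,\bk}$ that is non-zero on the pull-back of every non-zero subbundle. Applying this to the maximal destabilizing subbundle gives
\begin{equation}\label{mumax}
(F\cdot\gamma)\,\mu_{\max}(\cW_{p,\bk})\leq mp\,\cL\cdot\gamma-\sum_j\mu_jk_j .
\end{equation}

Now let $p_1+\dots+p_q=N_m$ and regard $\det\cV$ as a subbundle of $\cV^{\otimes p_1}\otimes\dots\otimes\cV^{\otimes p_q}$. In each factor choose a basis of rational sections adapted to the filtration. Expand a non-zero rational section $\Delta$ of $\det\cV$ in the resulting products $u_1\otimes\dots\otimes u_q$, and let $\bk$ be the least value of $\sum_i\ord u_i$ that occurs.

The initial parts of the basis elements of a given finite order are linearly independent over $\C(Y)$. Hence they are linearly independent over $\C$ on the very general fiber $X$, and their external products are linearly independent on $X^q$. It follows that the germ of $\Delta$ on $\prod_iZ_\nu(x_i)^{p_i}$ has order exactly $\bk$. As the points are very general, this holds for all $m$ and $(p_i)$ at once. If $\bk$ is finite, $\det\cV$ maps non-trivially to some $\bigotimes_i\cW_{p_i,\bk_i}$ with $\sum_i\bk_i=\bk$. Maximal slopes on $Y$ are additive under tensor products, so \eqref{mumax} yields
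\begin{equation}\label{det}
(F\cdot\gamma)\deg\cV\leq mN_m\,\cL\cdot\gamma-\sum_j\mu_jk_j .
\end{equation}

Finally, let $p_i$ be the number of elements of $\Lambda_m$ with first entry $i$. Take a basis $s_{i,\alpha}$ of $H^0(X,mL)$ realizing $\Lambda_m$. Up to a non-zero constant, $\Delta$ is the determinant of this basis evaluated at $N_m$ points. Since $s_{i,\alpha}$ vanishes on $Z_\nu(x_{i'})$ for $i'<i$, the matrix is block triangular on $\prod_iZ_\nu(x_i)^{p_i}$. For fixed $i$, the initial parts of the $s_{i,\alpha}$ are polynomials with distinct least monomials, so they are linearly independent. The determinant of the $i$-th diagonal block therefore has order $\sum_\alpha\mdeg\alpha$. Thus $\bk=\sum_{\Lambda_m}\mdeg\alpha$, and \eqref{det} is the assertion.
\end{proof}

\subsection{Counting the exponents}

\begin{prop}\label{count}
For $1\leq j\leq\nu$ we have
\begin{equation*}
\liminf_{m\to\infty}\ \frac{1}{mN_m}\sum_{(i,\alpha)\in\Lambda_m}\big(\abs{\alpha^{(1)}}+\dots+\abs{\alpha^{(j)}}\big)\ \geq\ \frac{\ell\,d_j}{n+1}.
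\end{equation*}
\end{prop}

\begin{proof}
Put $d=d_j$ and write $\alpha=(\beta,\alpha')$ with $\beta\in\N^d$. We cut $\Lambda_m$ into the slices
\begin{equation*}
A_{i,\alpha'}(m):=\{\beta\in\N^d:\ (i,(\beta,\alpha'))\in\Lambda_m\}.
\end{equation*}
Monomials in the first $d$ variables precede all the others. So if a section of $kL$ does not vanish identically on $Z_j(x_i)$, its least exponent at $x_i$ has the form $(\beta,0)$. Let $\Gamma_i(k)$ be the set of these $\beta$. Its cardinality is the rank of the restriction of $H^0(X,kL)$ to the Zariski closure $\bar Z_j(x_i)$. Multiplication of sections gives
\begin{equation}\label{module}
A_{i,\alpha'}(m)+\Gamma_i(k)\subset A_{i,\alpha'}(m+k).
\end{equation}

By Theorem \ref{CP}, $\bar Z_j(x_i)$ is a rationally connected variety of dimension $d$, which agrees with the leaf near $x_i$. The closures of general leaves form a bounded family. Hence, uniformly in $i$,
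\begin{equation}\label{Hilbert}
\abs{\Gamma_i(k)}\geq h(k),\qquad h(k)=\frac{(\ell k)^d}{d!}-O(k^{d-1}).
\end{equation}
Boundedness also gives an integer $k_0$ such that the ideals of all the $\bar Z_{j'}(x_i)$, $0\leq j'\leq\nu$, are generated by sections of $k_0L$. Let $z_a$ be a variable in the block $j'\leq j$. Some section of $k_0L$ vanishes on $\bar Z_{j'-1}(x_i)$ and has linear part $z_a$ on $Z_\nu(x_i)$. Each of its other monomials has larger multidegree than $z_a$. Thus $\Gamma_i(k_0)$ contains $0$ and all the unit vectors, and $\Gamma_i(dk_0)\supset\{0,1\}^d$.

For non-empty finite sets $A,\Gamma\subset\N^d$, the Brunn--Minkowski inequality applied to $A+[0,1]^d$ and $\Gamma+[0,1]^d$ reads
\begin{equation*}
\big|A+\Gamma+\{0,1\}^d\big|^{1/d}\geq\abs{A}^{1/d}+\abs{\Gamma}^{1/d}.
\end{equation*}
Fix a large $k$ and put $k'=k+dk_0$. Raising this inequality to the power $d+1$ and using \eqref{module}, we get
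\begin{equation*}
\abs{A_{i,\alpha'}(m+k')}^{1+1/d}\geq\abs{A_{i,\alpha'}(m)}^{1+1/d}+(d+1)\,h(k)^{1/d}\,\abs{A_{i,\alpha'}(m)} .
\end{equation*}
This is trivially true for an empty slice as well. Therefore $\Theta(m):=\sum_{i,\alpha'}\abs{A_{i,\alpha'}(m)}^{1+1/d}$ satisfies
\begin{equation*}
\Theta(m+k')\geq\Theta(m)+(d+1)\,h(k)^{1/d}N_m .
\end{equation*}
Since $N_m\sim L^nm^n/n!$, the sum $N_{m-k'}+N_{m-2k'}+\cdots$ is asymptotic to $mN_m/((n+1)k')$. We let first $m\to\infty$ and then $k\to\infty$. By \eqref{Hilbert},
\begin{equation}\label{Theta}
\liminf_{m\to\infty}\frac{\Theta(m)}{mN_m}\geq\frac{d+1}{n+1}\cdot\frac{\ell}{(d!)^{1/d}} .
\end{equation}

Among subsets of $\R^d_{\geq0}$ of given volume, the integral of $y_1+\dots+y_d$ is least for a simplex $\{y_1+\dots+y_d\leq c\}$. For the set $A+[0,1]^d$ this says
\begin{equation*}
\sum_{\beta\in A}\Big(\abs{\beta}+\frac d2\Big)\geq\frac{d}{d+1}\,(d!)^{1/d}\abs{A}^{1+1/d}.
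\end{equation*}
Summing over the slices and inserting \eqref{Theta} proves the proposition.
\end{proof}

By Riemann--Roch, $\deg f_*\cL^m/(mN_m)\to e$. We also have
\begin{equation*}
\sum_j\mu_j\abs{\alpha^{(j)}}=\sum_j(\mu_j-\mu_{j+1})\big(\abs{\alpha^{(1)}}+\dots+\abs{\alpha^{(j)}}\big),
\end{equation*}
and all the coefficients $\mu_j-\mu_{j+1}$ are positive. Propositions \ref{degree} and \ref{count} now give
\begin{equation*}
(\cL-eF)\cdot\gamma\geq\frac{\ell}{n+1}\sum_j(\mu_j-\mu_{j+1})\,d_j .
\end{equation*}
Together with \eqref{degF}, this is \eqref{goal}. Theorem B is proved.

\section{Destabilizing rays and their test configurations}

We return to the polarized manifold $(X,L)$ and a number $t$ as in the second statement of Theorem A. Decreasing $t$ slightly, we may assume that it is rational. Fix rational numbers
\begin{equation*}
\frac{n+1}{\ell(L)}<t_0<t_1<t_2<t
\end{equation*}
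with $K_X+t_0L$ ample. The aim of this section is the following coercivity estimate.

\begin{thm}\label{coercive}
There are an admissible $k$ and a constant $C$ such that
\begin{equation*}
B_k(\phi)\geq t_2E(\phi)-C\qquad(\phi\in\cH_0).
\end{equation*}
\end{thm}

We argue by contradiction, and assume throughout the section that no such $k$ and $C$ exist.

\subsection{One ray for all degrees}

\begin{lem}\label{ray}
There is an $S^1$-invariant $\omega_0$-psh function $\Phi\leq0$ on $X\times\D$ such that, for almost every $r>0$ and every admissible $k$,
\begin{equation}\label{rayineq}
\sup_X\phi^r=0,\qquad E(\phi^r)\geq-r,\qquad B_k(\phi^r)\leq C_0-t_2r .
\end{equation}
\end{lem}

\begin{proof}
Choose $\phi_j\in\cH_0$ with $B_{k_1j!}(\phi_j)\leq-t_2T_j-j$, where $T_j=-E(\phi_j)$. By Lemma \ref{Bk}(1) and Theorem \ref{MT}, the left-hand side is at least $-C_t(1+T_j)$. Hence $T_j\to\infty$.

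Let $(\phi_j^r)_{0\leq r\leq T_j}$ be the weak geodesic from $0$ to $\phi_j$. It satisfies $\sup_X\phi_j^r=0$ and $E(\phi_j^r)=-r$. As soon as $k$ divides $k_1j!$, Lemma \ref{Bk}(1)--(3) gives $B_k(\phi_j^r)\leq C_0-t_2r$.

The functions $\Phi_j$ are non-positive and bounded in $L^1_{\mathrm{loc}}$. A subsequence converges in $L^1_{\mathrm{loc}}(X\times(\D\setminus\{0\}))$ to an invariant $\omega_0$-psh function $\Phi\leq0$, which extends across $\tau=0$. After a further extraction, $\phi_j^r\to\phi^r$ in $L^1(X)$ for almost every $r$. For these $r$, \eqref{rayineq} follows from Hartogs' lemma, the semicontinuity of $E$ and Lemma \ref{Bk}(4).
\end{proof}

\subsection{Approximation by multiplier ideals}
We use the Ohsawa--Takegoshi theorem in the following standard form (see \cite{Dem12}). There are $m_0\in\N$ and $C>0$ such that, for every $m\geq1$ and every point $(x,\tau)$ with $\abs{\tau}\leq1/2$, some holomorphic section $\sigma$ of $(m+m_0)L$ over $X\times\D$ satisfies
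\begin{equation}\label{OT}
\abs{\sigma(x,\tau)}^2=e^{m\Phi(x,\tau)},\qquad\int_{X\times\D}\abs{\sigma}^2e^{-m\Phi}\leq C .
\end{equation}

Fix a large $m$, to be specified later, such that $ML$ is very ample for $M:=m+m_0$. Consider the spaces
\begin{equation*}
W_a:=\Big\{\sigma\in H^0(X,ML):\ \int_{X\times\D}\abs{\tau^a\sigma}^2e^{-m\Phi}<\infty\Big\}\qquad(a\in\N).
\end{equation*}
They increase with $a$, and they exhaust $H^0(X,ML)$ by Theorem \ref{MT} and \eqref{rayineq}. Take a basis $(\sigma_i)$ adapted to this filtration, and let $a_i$ be the least $a$ with $\sigma_i\in W_a$. The sections $\tau^{a_i}\sigma_i$ lie in the multiplier ideal of $m\Phi$. Put
\begin{equation*}
\Psi:=\frac1M\log\sum_i\abs{\tau}^{2a_i}\abs{\sigma_i}^2,
\end{equation*}
and let $\psi^r$ be the corresponding ray. By construction,
\begin{equation}\label{int1}
\int_0^\infty e^{-r}\Big(\int_Xe^{M\psi^r-m\phi^r}\,\Omega\Big)dr<\infty .
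\end{equation}

\begin{lem}\label{domination}
The difference $\Phi-\Psi$ is bounded above on $X\times\{0<\abs{\tau}\leq1/2\}$.
\end{lem}

\begin{proof}
Let $\sigma$ be as in \eqref{OT}. The terms of its Taylor series in $\tau$ are orthogonal for the invariant weight $e^{-m\Phi}$, so the coefficient of $\tau^a$ lies in $W_a$. Hence $\sigma=\sum_ig_i(\tau)\sigma_i$, where $g_i$ vanishes to order at least $a_i$. Since $\Phi\leq0$, the $g_i$ are bounded in $L^2(\D)$ independently of the chosen point. Thus $\abs{g_i}\leq C'\abs{\tau}^{a_i}$ for $\abs{\tau}\leq1/2$. Evaluating at the chosen point gives $M\Phi\leq m\Phi\leq M\Psi+C''$.
\end{proof}

Since $\sup_X\phi^r=0$, the lemma forces one of the $a_i$ to vanish, say $a_1=0$. Consequently
\begin{equation}\label{top}
\abs{\sigma_1}^{2/M}\leq e^{\psi^r}\qquad(r\geq0).
\end{equation}

The sections $\tau^{a_i}\sigma_i$ generate an ideal cosupported in $X\times\{0\}$, which we extend trivially to $X\times\P^1$. Let $\pi\colon\cX\to X\times\P^1$ be a $\C^*$-equivariant log resolution of this ideal and of $X\times\{0\}$ which is an isomorphism over $\tau\neq0$. Let $\cO(-G)$ be the inverse image of the ideal. Then $\cL:=\pi^*L-\frac1MG$ is semiample over $\P^1$. So $(\cX,\cL)$ is a compactified test configuration, and $\Psi$ defines a smooth metric on $\cL$ over $\D$. The slope formula for the energy \cite{BHJ19}, Lemma \ref{domination} and \eqref{rayineq} give
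\begin{equation}\label{slope}
\frac{\cL^{n+1}}{(n+1)V}=\lim_{r\to\infty}\frac{E(\psi^r)}{r}\geq-1 .
\end{equation}

\begin{prop}\label{section}
There are an admissible $k$ and $s\in H^0(X,k(K_X+tL))$ with $\sup_X\abs{s}=1$ such that
\begin{equation}\label{int2}
\int_0^\infty e^{-t_1r}\,I(s,\psi^r)\,dr<\infty .
\end{equation}
\end{prop}

\begin{proof}
Let $F$ be the fiber over $\infty$. By \eqref{slope} we have $(\cL+F)^{n+1}\geq0$. Theorem B with $\ell=(n+1)/t_0$ shows that $K^{\log}_{\cX/\P^1}+t_0(\cL+F)$ is pseudoeffective. This class is ample on the general fiber, so adding a large multiple of $F$ makes it big. By convexity, any positive multiple of $F$ does the same.

Fix a rational $c\in(t_0,t_1)$. For sufficiently divisible $k$, the line bundle $k(K^{\log}_{\cX/\P^1}+t_0\cL+cF)$ then has a non-zero section $S$, which we may take to be an eigenvector of $\C^*$. Over $\C^*$ it has the form $S=\tau^as_0$ with $s_0\in H^0(X,k(K_X+t_0L))$. The pole order at $\infty$ gives $a\leq kc$.

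Over $\C$, the product $S\otimes(d\tau/\tau)^k$ is a holomorphic section of $k(K_\cX+\cX_{0,\mathrm{red}}+t_0\cL)$. Therefore the volume form
\begin{equation*}
\abs{\tau}^{2a/k}\abs{s_0}^{2/k}e^{-t_0\Psi}\ \Omega\wedge\frac{i\,d\tau\wedge d\bar\tau}{\abs{\tau}^2}
\end{equation*}
has at most logarithmic poles along the normal crossing divisor $\cX_{0,\mathrm{red}}$. It becomes integrable over $\D$ after multiplication by any positive power of $\abs{\tau}$. Since $a/k<t_1$, we obtain
\begin{equation*}
\int_0^\infty e^{-t_1r}\Big(\int_X\abs{s_0}^{2/k}e^{-t_0\psi^r}\,\Omega\Big)dr<\infty .
\end{equation*}
Let $s=s_0\,\sigma_1^{k(t-t_0)/M}$. By \eqref{top}, $I(s,\psi^r)$ is at most the inner integral. It remains to rescale $s$.
\end{proof}

\subsection{Comparison of the integrals}
We now specify $m$. First choose $\kappa\in(0,1)$ with
\begin{equation}\label{kappa}
\kappa\,(1+C_{4t})<t_2-t_1 .
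\end{equation}
Then take $m$ so large that $t/M\leq\kappa/2$ and $m_0/M\leq\kappa$. Put $\kappa'=(1-\kappa)t/M$, so that $\kappa'\leq\kappa/2$ and $m\kappa'\geq(1-2\kappa)t$.

Let $s$ be given by Proposition \ref{section}. Since $\abs{s}\leq1$ and $\phi^r\leq0$,
\begin{equation*}
\abs{s}^{2/k}e^{-t\phi^r}\leq\big(\abs{s}^{2/k}e^{-t\psi^r}\big)^{1-\kappa}\,\big(e^{M\psi^r-m\phi^r}\big)^{\kappa'}\,\big(e^{-4t\phi^r}\big)^{\kappa-\kappa'} .
\end{equation*}
The three exponents add up to one. By \eqref{int1} and \eqref{int2}, there are arbitrarily large $r$ for which \eqref{rayineq} holds and
\begin{equation*}
I(s,\psi^r)\leq e^{t_1r},\qquad\int_Xe^{M\psi^r-m\phi^r}\,\Omega\leq e^r .
\end{equation*}
For these $r$, H\"older's inequality and Theorem \ref{MT} give
\begin{equation*}
t_2r-C_0\leq-B_k(\phi^r)\leq\log I(s,\phi^r)\leq t_1r+\kappa r+\kappa\,C_{4t}(1+r).
\end{equation*}
As $r\to\infty$ this contradicts \eqref{kappa}. Theorem \ref{coercive} follows.

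\section{Proof of the curvature bound}

\subsection{Smoothing the Bergman energy}
The functional $B_k$ is a maximum, and the sections attaining it have zeros. We therefore replace it by an average of high order over smooth positive densities.

Fix $k$ as in Theorem \ref{coercive} and a Hermitian norm $\|\cdot\|$ on $H^0(X,k(K_X+tL))$. Let $\Sigma$ be the unit sphere, and put $\rho=\sum_i\abs{s_i}^2$ for an orthonormal basis $(s_i)$. Then $\rho>0$ and $\abs{s}^2\leq\|s\|^2\rho$. For $p=(s,\e)\in\Sigma\times(0,1)$ define
\begin{equation*}
g_p:=\big(\abs{s}^2+\e\rho\big)^{1/k},\qquad J_p(\phi):=\int_Xg_p\,e^{-t\phi}\,\Omega .
\end{equation*}
The form $k(\theta+dd^c\log g_p)$ is the restriction of a Fubini--Study form. Hence
\begin{equation}\label{gp}
\theta+dd^c\log g_p>0,\qquad\|g_p\|_{C^3}\leq C\e^{-3},
\end{equation}
where the second estimate follows by direct differentiation. Moreover, $J_p(\phi)\geq c>0$ for all $p$ and all $\phi\leq0$, by compactness of $\Sigma$.

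Let $dp=\e^3\,ds\,d\e$, where $ds$ is the round measure on $\Sigma$. For $q>0$ set
\begin{equation*}
\tilde B(\phi):=\frac1q\log\int J_p(\phi)^{-q}\,dp,\qquad D(\phi):=\tilde B(\phi)-tE(\phi).
\end{equation*}
The functional $\tilde B$ is non-decreasing in $\phi$, and $D$ is unchanged when a constant is added to $\phi$.

\begin{lem}\label{Dcoercive}
If $q$ is large, there are $\eta,C>0$ such that $D\geq-\eta E-C$ on $\cE_0^1$.
\end{lem}

\begin{proof}
Both $E$ and $\tilde B$ are continuous along decreasing sequences in $\cE^1$. By regularization we may thus assume $\phi\in\cH_0$. Put $T=-E(\phi)$. Theorem \ref{coercive} gives $s_*\in\Sigma$ with $I(s_*,\phi)\leq Ce^{t_2T}$.

Define $\delta\in(0,1)$ by $\delta^{2/k}=e^{-C_t(1+T)}$. If $\|s-s_*\|\leq\delta$ and $\e\leq\delta^2$, then $g_p\leq C(\abs{s_*}^{2/k}+\delta^{2/k})$, and Theorem \ref{MT} gives $J_p(\phi)\leq Ce^{t_2T}$. The set of such $p$ has measure at least a constant times a fixed power of $\delta$. This is at least $e^{-C'(1+T)}$, with $C'$ independent of $q$ and $\phi$. Therefore
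\begin{equation*}
D(\phi)\geq\Big(t-t_2-\frac{C'}{q}\Big)T-C .
\end{equation*}
It suffices to take $q>C'/(t-t_2)$.
\end{proof}

\subsection{The minimizer and its Ricci curvature}
Fix such a $q$. By Lemma \ref{Dcoercive}, a minimizing sequence for $D$ in $\cE^1_0$ has bounded energy, so a subsequence converges in $L^1$ to some $\phi\in\cE_0^1$. Along this subsequence $\tilde B$ converges to $\tilde B(\phi)$, by Lemma \ref{Bk}(4) and dominated convergence. Since $E$ is upper semicontinuous, $\phi$ minimizes $D$ on $\cE^1$.

We derive the Euler--Lagrange equation as in \cite{BBGZ13}. Let $u$ be continuous, and let $P(\phi+hu)$ be the largest $\omega_0$-psh function below $\phi+hu$. By \cite[Lemma 4.2]{BBGZ13}, the function $h\mapsto E(P(\phi+hu))$ has derivative $V^{-1}\int_Xu\,\omega_\phi^n$ at $h=0$. By monotonicity of $\tilde B$,
\begin{equation*}
\tilde B(\phi+hu)-tE(P(\phi+hu))\geq D(P(\phi+hu))\geq D(\phi),
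\end{equation*}
with equality at $h=0$. Differentiating, we find
\begin{equation}\label{EL}
\frac1V\,\omega_\phi^n=g\,e^{-t\phi}\,\Omega,\qquad
g:=\int g_p\,w(p)\,dp,\qquad
w(p):=\frac{J_p(\phi)^{-q-1}}{\int J_{p'}(\phi)^{-q}\,dp'} .
\end{equation}

The weight $w$ is positive and bounded. Thanks to \eqref{gp} and the factor $\e^3$ in $dp$, the function $g$ is positive and of class $C^3$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{positive}
\theta+dd^c\log g\ \geq\ \frac1g\int(\theta+dd^c\log g_p)\,g_p\,w(p)\,dp\ >\ 0 .
\end{equation}

The regularity of $\phi$ follows from known results, in four steps.
\begin{itemize}
\item[(1)] The density in \eqref{EL} lies in $L^2$ by Theorem \ref{MT}. So $\phi$ is continuous, by Ko{\l}odziej's theorem \cite{Kol98} and uniqueness of solutions in $\cE^1$ \cite{GZ17}.
\item[(2)] The density has the form $e^{\chi^+-\chi^-}$ with bounded quasi-psh functions $\chi^+=\log g$ and $\chi^-=t\phi$. For such densities the Laplacian of $\phi$ is $O(e^{-\chi^-})$ \cite[Appendix B]{BBEGZ19}. Hence it is bounded, and $\phi\in C^{1,\alpha}$.
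\item[(3)] A solution with bounded Laplacian and positive H\"older density is of class $C^{2,\alpha}$ \cite{Wan12}.
\item[(4)] The equation is now uniformly elliptic with right-hand side in $C^{2,\alpha}$. Schauder theory gives $\phi\in C^{4,\alpha}$.
\end{itemize}
We may therefore apply $-dd^c\log$ to \eqref{EL}. By \eqref{positive},
\begin{equation*}
\Ric\omega_\phi=t\omega_\phi-(\theta+dd^c\log g)<t\omega_\phi .
\end{equation*}
This strict inequality is preserved when $\phi$ is approximated in $C^4$ by smooth functions. The proof of Theorem A is complete.

\subsection{Consequences and an example}

\begin{cor}\label{consequences}
Let $(X,L)$ be a polarized manifold of dimension $n$.
\begin{itemize}
\item[(1)] For every $\e>0$, some metric in $c_1(L)$ has scalar curvature $\operatorname{tr}_\omega\Ric\omega<n(n+1)+\e$ everywhere.
\item[(2)] Suppose that no positive-dimensional rationally connected subvariety of $L$-degree one passes through a very general point. Then some $\omega\in c_1(L)$ satisfies $\Ric\omega<(n+1)\omega$.
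\item[(3)] Suppose that $X$ is not uniruled and $t>0$. Then some $\omega\in c_1(L)$ satisfies $\Ric\omega<t\omega$ if and only if $K_X+tL$ is ample.
\end{itemize}
\end{cor}

\begin{proof}
Taking the trace in Theorem A gives (1). In (2) we have $\ell(L)\geq2^{1/n}$ and $(X,L)\not\simeq(\P^n,\cO(1))$. The latter implies that $K_X+nL$ is nef \cite{Fuj87}, so Theorem A applies with $t=n+1$. In (3) we have $\ell(L)=\infty$, and the necessity of ampleness is clear.
\end{proof}

\begin{rem}
The threshold $(n+1)/\ell(L)$ is visible even when the cohomological condition is much weaker. For $a\geq n\geq2$, let $(X,L)$ be the toric $\P^1$-bundle over $\P^{n-1}$ with moment polytope
\begin{equation*}
P_a=\{x\in\R^n_{\geq0}:\ x_n\leq1,\ x_1+\dots+x_{n-1}\leq1+a(1-x_n)\}.
\end{equation*}
Here $K_X+2L$ is nef and $\ell(L)=1$. Suppose that a torus-invariant metric satisfies $\Ric\omega\leq t\omega$, and let $u$ be its convex potential on $\R^n$. Then $\chi=tu+\log\det\nabla^2u$ is a convex potential for $K_X+tL$, so $\partial_n\chi\geq1$. If $b$ is the barycenter of $P_a$, it follows that
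\begin{equation*}
0=\int_{\R^n}\partial_n\big(e^{\chi-tu}\big)\geq(1-t\,b_n)\operatorname{vol}(P_a).
\end{equation*}
Hence $t\geq1/b_n$ for invariant metrics, and $1/b_n\to n+1$ as $a\to\infty$.
\end{rem}

\end{document}
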